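\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Dk}{\mathcal{D}}
\newcommand{\rb}{\bar\rho}
\newcommand{\rs}{\rho_\sharp}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\norm}[1]{\lVert #1\rVert}

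\begin{document}

\title{Eventual regularity for the three-dimensional\\ compressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that finite energy weak solutions of the three-dimensional isentropic Navier--Stokes equations become regular after a finite time. The result holds for every adiabatic exponent $\gamma>\frac32$, that is, in the whole Lions--Feireisl range. The data may be large, may contain vacuum, and may have unbounded density. After a waiting time the density is bounded, the velocity has the regularity of Hoff's small-energy solutions, and the energy inequality is an equality. For a gas of finite mass in the whole space, the waiting time is at most a constant times the power $2\gamma/(\gamma+3)$ of the initial energy, and we find the exact asymptotics of the maximal pressure and of the energy. For $\gamma<3$, which includes the monatomic gas, the dissipation is supercritical and Leray's argument is not available. We adapt the strategy of Otto, Schubert, and Westdickenberg for the Mullins--Sekerka evolution. The role of Allard's theorem is played by the decay across scales of a second-order excess, built from a truncated pressure and a density-weighted resolvent.
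\end{abstract}

\section{Introduction}

The isentropic Navier--Stokes equations
\begin{align}\label{eq:ns}
\partial_t\rho+\Div(\rho u)=0,\qquad \partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla p=Lu,\qquad p=\rho^\gamma,
\end{align}
couple a transport equation for the density $\rho\ge0$ of a gas to a parabolic equation for its velocity $u$. Here $Lu=\mu\Delta u+(\nu-\mu)\nabla\Div u$ with constants $\mu,\nu>0$. The evolution conserves mass and dissipates energy. For every $\tau>0$ it is invariant under
\begin{align}\label{eq:scaling}
\rho_\tau(x,t)=\tau^{\frac1\gamma}\rho(\ell x,\tau t),\qquad u_\tau(x,t)=\frac\tau\ell\, u(\ell x,\tau t),\qquad \ell=\tau^{\frac{\gamma+1}{2\gamma}}.
\end{align}

Leray \cite{Ler} showed that his weak solutions of the incompressible equations are regular after a finite time. We ask whether the same is true of the weak solutions of \eqref{eq:ns} introduced by Lions \cite{Lio} and by Feireisl, Novotn\'y, and Petzeltov\'a \cite{FNP}. Their density is only known to lie in a low Lebesgue space, and its equation has no smoothing effect. We treat three settings, with reference density $\rb\in\{0,1\}$:
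\begin{itemize}
\item[(V)] $\Omega=\R^3$ with vacuum at infinity, $\rb=0$, and finite, positive mass;
\item[(P)] $\Omega=\R^3$ with positive density at infinity, $\rb=1$;
\item[(T)] $\Omega=\R^3/\mathbb{Z}^3$, with the usual normalization $\int\rho=\rb=1$ and $\int\rho u=0$.
\end{itemize}
The quantities that we monitor are the energy and the dissipation,
\begin{align*}
\E:=\int\tfrac12\rho|u|^2+H(\rho),\qquad D:=a(u,u),
\end{align*}
where
\begin{align*}
H(\rho):=\frac{\rho^\gamma-\rb-\gamma\rb(\rho-\rb)}{\gamma-1},\qquad a(f,g):=\int\mu\curl f\cdot\curl g+\nu\Div f\Div g .
\end{align*}
The space of velocities is $\X:=H^1(\Omega)$ if $\rb=1$ and $\X:=\{f\in L^6:\nabla f\in L^2\}$ if $\rb=0$.

\begin{definition}\label{def:weak}
A pair $(\rho,u)$ with $\rho\geq0$, $u\in L^2_{\mathrm{loc}}([0,\infty);\X)$, and $\E\in L^\infty(0,\infty)$ is a weak solution if \eqref{eq:ns} holds in distributions, with initial data $\rho_0$, $(\rho u)_0$ of finite energy $\E_0$, and if
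\begin{align}\label{eq:renorm}
\partial_tb(\rho)+\Div(b(\rho)u)+(\rho b'(\rho)-b(\rho))\Div u=0
\end{align}
for all $b\in C^1([0,\infty))$ that are constant near infinity. In case (V) we also require $\rho\in L^\infty(0,\infty;L^1)$.
\end{definition}

We assume the energy inequality in its differential form.
\begin{quote}\textbf{Hypothesis (H).} There holds $\E\le\E_0$ almost everywhere, and $\ddt\E+D\le0$ in distributions on $(0,\infty)$.
\end{quote}

Regularity is expressed through the vorticity $\omega:=\curl u$ and the effective viscous flux
\begin{align*}
F:=\nu\Div u-(p-\bar p),\qquad\text{where $\bar p:=\rb$ on $\R^3$ and $\bar p:=\textstyle\int p$ on the torus.}
\end{align*}

\begin{definition}\label{def:reg}
A weak solution is regular on an open time interval if $\ddt\E=-D$ there and, locally in this interval,
\begin{align}\label{eq:class}
\rho\in L^\infty_tL^\infty_x,\qquad \nabla u\in L^\infty_t(L^2_x\cap L^6_x),\qquad \nabla F,\ \nabla\omega\in L^\infty_tL^2_x\cap L^2_tL^6_x .
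\end{align}
\end{definition}

This is the regularity of the small-energy solutions of Hoff \cite{Hof95}. It implies that $\Div u$ and $\curl u$ lie locally in $L^2_tL^\infty_x$. The rescaling \eqref{eq:scaling} multiplies the energy by $\tau^{-\beta}$, where
\begin{align*}
\beta:=\frac{\gamma+3}{2\gamma}.
\end{align*}

\begin{theorem}[Eventual regularity]\label{thm:main}
Let $\gamma>\frac32$ and consider a weak solution satisfying \textbf{(H)}. There is a time $T_r<\infty$ such that the solution is regular on $(T_r,\infty)$.

In case (V) there is a constant $C=C(\gamma,\mu,\nu)$ such that one can take
\begin{align}\label{eq:Tr}
T_r\le C\,\E_0^{\frac{2\gamma}{\gamma+3}},\qquad\text{and}\qquad t\,\norm{p(t)}_\infty\le\frac\nu\gamma+C\Big(\frac{T_r}t\Big)^{\frac\beta8}\quad\text{for }t>T_r .
\end{align}
Moreover,
\begin{align}\label{eq:limits}
\lim_{t\to\infty}t\,\norm{p(t)}_\infty=\frac\nu\gamma,\qquad \lim_{t\to\infty}t^{1-\frac1\gamma}\E(t)=\frac1{\gamma-1}\Big(\frac\nu\gamma\Big)^{1-\frac1\gamma}\int\rho_0 .
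\end{align}

In cases (P) and (T) there holds $\norm{\rho(t)}_\infty\to1$ and $\norm{u(t)}_\infty\to0$. In case (T) the time $T_r$ is bounded in terms of $\gamma,\mu,\nu$, and $\E_0$. In case (P) it is bounded in terms of these and $\V_0:=\norm{\rho_0-1}_1+\norm{(\rho u)_0}_1$, whenever $\V_0$ is finite.
\end{theorem}

\begin{remark}[Uniqueness]
The theorem applies to every weak solution satisfying \textbf{(H)}, however it was constructed. We never restart the evolution, and we use no weak--strong uniqueness principle.
\end{remark}

\begin{remark}[The dimensionless quantity]\label{rem:dim}
Leray's argument, like that of \cite{OSW}, finds a time at which a dimensionless product of energy and dissipation is small. For \eqref{eq:ns} this product is $\E^{\gamma-3}D^{\gamma+3}$. If $\gamma<3$, the energy enters with a negative power. Equivalently, \eqref{eq:scaling} multiplies $D$ by $\tau^{1-\beta}$ with $\beta>1$, so that a bound on $D$ deteriorates on small scales. The main point of Theorem~\ref{thm:main} is that it covers this supercritical range, which contains the monatomic exponent $\gamma=\frac53$. The dimensionless quantity that we use is $t^{-\beta}\E$.
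\end{remark}

\begin{remark}[What is not covered]
We use $\gamma>\frac32$ to control $\int\rho|f|^2$ by the norm of $f$ in $\X$, with a little integrability to spare. The proof does not apply to $\gamma\le\frac32$ or to domains with boundary.
\end{remark}

\subsection{Review of literature}

\paragraph{Existence} Global weak solutions for large data were constructed in \cite{Lio} for $\gamma\ge\frac95$ and in \cite{FNP} for $\gamma>\frac32$. The differential energy inequality is part of the notion of finite energy weak solution in \cite{FNP}. For the periodic case see also \cite{BFH}, with zero noise, and for finite mass on unbounded domains see \cite{DF}. In case (P) the standard constructions record only the energy inequality from time zero, and there \textbf{(H)} is an additional assumption. Existence on the torus has very recently been extended to $\gamma>\frac43$ in \cite{HPZ}; see also \cite{LZ}.

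\paragraph{Regularity} Solutions with bounded density exist for short times \cite{Des}. They exist for all times if the initial density is bounded and the energy is small in terms of stronger norms of the data \cite{Hof95,HLX,LX}; see also \cite{DM}. A weak solution with smooth data coincides with the strong solution as long as the latter exists \cite{FJN}. None of these results applies to a weak solution at a late time, because its density is not known to be bounded at any positive time. The regularity of weak solutions and the validity of the energy equality are recorded as open in \cite[Section~1]{DM}, and we are not aware of a published eventual regularity theorem for them.

\paragraph{Relaxation rates} On bounded domains the energy of weak solutions decays exponentially. This was shown in \cite{FZZ} under an upper bound on the density and in \cite{PS} without it; for potential forces see \cite{KPX,SX}. These results give convergence in the energy norm only. With vacuum at infinity, algebraic decay of the pressure in $L^r$, $r<\infty$, is proved in \cite{LX} for classical solutions of small energy. The limits \eqref{eq:limits} give the exact behavior for $r=\infty$ and $r=1$, for weak solutions of any size.

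\subsection{Discussion of optimality}

A waiting time cannot be avoided in general, since for certain exponents $\gamma$ smooth solutions of finite energy implode \cite{MRRS}. The power of $\E_0$ in \eqref{eq:Tr} is the only one compatible with \eqref{eq:scaling}. As $\gamma\to\infty$ it tends to Leray's exponent $2$. The class \eqref{eq:class} cannot be replaced by a class of smooth functions, because discontinuities of the density persist even for small data \cite{Hof02}.

The constant in \eqref{eq:limits} comes from the equation $\nu\dot p=-\gamma p\,(p+F)$ along trajectories in case (V). We will show that $\norm F_\infty$ is integrable at infinity. Hence every particle forgets its initial pressure and approaches the solution $p=\nu/(\gamma t)$.

\subsection{Method}

We follow the plan by which Otto, Schubert, and Westdickenberg \cite{OSW} show that rough solutions of the Mullins--Sekerka evolution become Lipschitz graphs. There the energy alone forces a dimensionless quantity to become small within a quantified time. Allard's theorem \cite{All}, which rests on the decay of an excess, converts this smallness into regularity of the given weak solution. Relaxation is obtained from a Nash-type inequality together with a duality argument, which exploits the linearization even while the solution is far from equilibrium.

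\subsubsection{Small energy}
In case (V) the quantity $t^{-\beta}\E$ is small as soon as $t\gg\E_0^{1/\beta}$. In the other cases the reference density fixes a scale, and we need $\E$ itself to become small. For this we use the Nash and duality argument. Around a constant state it reduces to the Fourier splitting of Schonbek and Wiegner \cite{Sch,Wie}. The density is made to dissipate by a corrector of the kind used in \cite{FZZ,PS}. This step is auxiliary, and we do not optimize the rate.

\subsubsection{Regularity via excess decay}
Our main contribution is a substitute for Allard's theorem. At each level $k$, which corresponds to the timescale $1/k$, we truncate the pressure at height $k$ and construct a regularized velocity $v$ by solving a linear elliptic problem. The excess is the energy that the regularized state misses:
\begin{align*}
e_k=\int\tfrac12\rho|u-v|^2+\big(\text{potential energy above level }k\big).
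\end{align*}
It has three useful properties. First, $v$ is weighted with the density of the weak solution itself, so that no gradient of a density ever appears. Second, the part of the pressure above level $k$ enters the evolution of $e_k$ through $\int(p-k)_+\Div v$. The field $v$ expands at a rate of order $k$ wherever $p>k$, so this merely integrable part of the pressure produces damping. Third, the excess is of second order. For a linear flow $\partial_tu+Au=0$, our construction gives $u-v=A(k+A)^{-1}u$. Passing from $k$ to $\Theta k$ then reduces the contribution of the slow modes by a factor of order $\Theta^{-2}$, while the fast modes are damped in a time of order $1/k$.

The waiting times are summable over geometric levels, and we obtain $e_k\le k^{-19/10}$ at all these levels after a finite time. The scale-invariant size of $e_k$ is $k^{-\beta}$ and $\beta<\frac32$, which leaves room to absorb the nonlinear terms.

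Several tools are borrowed. The effective flux is due to Hoff \cite{Hof95} and Lions \cite{Lio}. Subtracting $\nu^{-1}\nabla\Delta^{-1}p$ from the velocity goes back to \cite{Hof02,Has}, and it is combined with a relative energy in \cite{PV}. The relative energy computation is modeled on \cite{FJN}. The final bound on the density uses the corrected logarithm of \cite{Lio,Des}, and the last step is a version of the two energy estimates of \cite{Hof95}.

\subsection{Notation and organization}

\begin{notation}[Norms and operators]
Integrals without a domain are over $\Omega$, and $\norm\cdot_d$ is the norm of $L^d(\Omega)$. We write
\begin{align*}
(f,g)_\rho:=\int\rho f\cdot g,\qquad |f|_\rho^2:=(f,f)_\rho,\qquad \dot f:=\partial_tf+u\cdot\nabla f,\qquad \rs:=\rho\one_{\rho>2}.
\end{align*}
On the torus, $\Delta^{-1}$ acts on the mean-free part. We denote by $\Pi_\Lambda$ the Fourier projection onto $\{|\xi|\le\Lambda\}$, and we set $Q:=\nabla\Delta^{-1}\Div$.
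\end{notation}

\begin{notation}[Order and time]
We write $A\ls B$ if $A\le CB$ with $C=C(\gamma,\mu,\nu)$, and $A\sim B$ if $A\ls B\ls A$. In Section~\ref{S:initial} and the appendix, constants may also depend on an upper bound for $\E_0$. Statements at a fixed time are meant for almost every time, and differential inequalities are meant in distributions.
\end{notation}

\paragraph{Organization.} Section~\ref{S:main} states three propositions and deduces the theorem from them. They are proved in Sections~\ref{S:initial}, \ref{S:excess}, and~\ref{S:late}. The appendix collects elementary facts, including the class of admissible test fields. Throughout, $\gamma>\frac32$ and $(\rho,u)$ is a weak solution satisfying \textbf{(H)}.

\section{Central propositions and proof of main theorem}\label{S:main}

The first proposition carries the solution through the initial layer.

\begin{proposition}\label{prop:1}
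In cases (P) and (T) there holds $\E(t)\to0$. With $C=C(\gamma,\mu,\nu,\E_0)$, we have $\E\le C\exp(-t/C)$ in case (T) and $\E\le C(1+\V_0^2)\,t^{-1/2}$ in case (P).
\end{proposition}

The second is the core of the paper. It turns small energy into subcritical bounds. We fix $d_*:=\frac{61}{20}>3$.

\begin{proposition}\label{prop:2}
There exists $\eps=\eps(\gamma,\mu,\nu)\in(0,1]$ such that if $\E\le\eps$ on $(0,\infty)$, then for $t>1$
\begin{align}\label{eq:sub}
\norm{\nabla u}_{L^2\cap L^{14/5}}+\norm{p-\rb}_{L^2\cap L^{14/5}}+\norm{\nabla u-\nu^{-1}\nabla^2\Delta^{-1}(p-\rb)}_{d_*}\ls1 .
\end{align}
\end{proposition}

The third upgrades these bounds to regularity.

\begin{proposition}\label{prop:3}
Suppose that $\E\le1$ and that \eqref{eq:sub} holds for $t>1$. Then the solution is regular on $(3,\infty)$. For $t>3$, the norms in \eqref{eq:class} over $(t,t+1)$ are $\ls1$, and
\begin{align}\label{eq:Fint}
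\int_t^{t+1}\norm F_\infty\dd s\ls\E(t)^{\frac18}.
\end{align}
\end{proposition}

The initial data play no role in the last two propositions, so they may be applied after a shift in time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1: Regularity.} In cases (P) and (T), Proposition~\ref{prop:1} gives a time $t_0$, with the stated dependence, after which $\E\le\eps$. We apply Propositions~\ref{prop:2} and~\ref{prop:3} from $t_0$ and set $T_r:=t_0+4$. The bound $\norm u_2^2\ls\E+\E^{2/3}\norm u_6^2$, obtained by splitting at $\rho=\frac12$, and $\norm{\nabla u}_{L^2\cap L^6}\ls1$ imply $\norm u_\infty\to0$.

In case (V), let $\tau_0:=(\E_0/\eps)^{1/\beta}$ and $T_r:=4\tau_0$. The two propositions apply to $(\rho_\tau,u_\tau)$ for every $\tau\ge\tau_0$. Hence the solution is regular on $(3\tau_0,\infty)$. Since $p$ and $F$ scale like inverse times, we also obtain $\norm{p(t)}_\infty\ls1/t$ for $t\geq T_r$ and $\int_{4\tau}^{5\tau}\norm F_\infty\ls(\tau_0/\tau)^{\beta/8}$. Summing over a geometric sequence of values of $\tau$ yields
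\begin{align}\label{eq:Ftail}
\int_t^\infty\norm F_\infty\dd s\ls\Big(\frac{T_r}t\Big)^{\frac\beta8}\qquad\text{for }t\ge T_r .
\end{align}

\textbf{Step 2: Trajectories.} Locally on $[T_r,\infty)$, the field $u$ is bounded, $\nabla u\in L^\infty_tL^6_x$, and $\Div u\in L^1_tL^\infty_x$. For such fields, DiPerna and Lions \cite{DL} provide an almost everywhere defined, invertible flow $X$ with $X(x,T_r)=x$. The flow and its inverse preserve null sets, and the bounded solution of the continuity equation is the push-forward of $\rho(T_r)\dd x$. It satisfies
\begin{align*}
\rho(X(x,t),t)=\rho(x,T_r)\exp\Big(-\int_{T_r}^t\Div u(X(x,s),s)\dd s\Big).
\end{align*}
If $\rho(x,T_r)>0$, then $\varpi(t):=1/p(X(x,t),t)$ solves $\nu\varpi'=\gamma(1+(F-\bar p)\varpi)$. Thus
\begin{align}\label{eq:ode}
\varpi(t)=\varpi(T_r)\exp A(T_r,t)+\frac\gamma\nu\int_{T_r}^t\exp A(s,t)\dd s,\qquad A(s,t):=\frac\gamma\nu\int_s^t(F-\bar p),
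\end{align}
where $F$ is evaluated along the trajectory.

In cases (P) and (T) we have $\bar p\to1$ and, by \eqref{eq:Fint}, $\int_t^{t+1}\norm F_\infty\to0$. Hence $\liminf\varpi\ge1$ uniformly in $x$. Since $\norm\rho_\infty\ge1$, this shows $\norm\rho_\infty\to1$.

\textbf{Step 3: Asymptotics in case (V).} Now $\bar p=0$. By \eqref{eq:Ftail} and $\beta<8$, the second term in \eqref{eq:ode} equals $\frac\gamma\nu t\,(1+O((T_r/t)^{\beta/8}))$, uniformly in $x$. The first term lies between $0$ and $C\varpi(T_r)$. Together with $p\ls1/t$ this gives \eqref{eq:Tr}. It also shows that $t\,p(X(x,t),t)\to\nu/\gamma$, uniformly on sets where $\rho(x,T_r)$ is bounded below. Mass is conserved, because $\rho u\in L^\infty_tL^1_x$. The first limit in \eqref{eq:limits} follows, and dominated convergence yields
\begin{align*}
t^{1-\frac1\gamma}\int p=\int\big(t\,p(X(x,t),t)\big)^{1-\frac1\gamma}\rho(x,T_r)\dd x\longrightarrow\Big(\frac\nu\gamma\Big)^{1-\frac1\gamma}\int\rho_0 .
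\end{align*}
Finally, $0\le\E-\int H\ls\norm\rho_{3/2}D$, so that $\ddt\E\le-c\,(\E-\int H)$ with some $c>0$ depending on the solution. Since $\int H=\frac1{\gamma-1}\int p$ is asymptotic to a power of $t$, Gronwall's lemma gives $\E/\int H\to1$.
\end{proof}

\section{Control of the initial layer}\label{S:initial}

In this section $\rb=1$, and constants may depend on $\E_0$. We set
\begin{align*}
n:=\rho-1,\qquad b:=\min\{p,2\}-1,\qquad S:=(1-\Delta)^{-1},
\end{align*}
and we augment the dissipation by $P_1:=\int b\,(b-Sb)$ and $P_2:=\int(p-2)_+$. We will use the elementary bounds
\begin{align}\label{eq:elem}
b^2+(p-2)_+\sim H,\qquad|b-\gamma n|\ls H,\qquad\norm{nu}_{L^2+L^{6/5}}\ls D^{\frac12},\qquad\norm{nu}_1\ls\E+D.
\end{align}
The third holds because $n$ is bounded in $L^3+L^{3/2}$. For the fourth, use $n^2\ls\rho H$ on $\{\rho\ge\frac12\}$ and $|\{\rho<\frac12\}|\ls\E$.

\begin{proof}[Proof of Proposition~\ref{prop:1}]
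\textbf{Step 1: A corrected energy.} The field $\varphi:=-\nabla Sb$ is admissible in the sense of Lemma~\ref{l:test}, and $\Div\varphi=b-Sb$. Thus $J:=(u,\varphi)_\rho$ satisfies $|J|\ls\E$ and
\begin{align*}
\ddt J=\int(p-1)(b-Sb)-a(u,\varphi)+(u,u\cdot\nabla\varphi)_\rho+(u,\partial_t\varphi)_\rho .
\end{align*}
The first term equals $P_1+\int(p-2)_+S(1-b)$. The kernel of $S$ is positive, and $1-b=(2-p)_+$. In case (P) this function exceeds $\frac12$ outside a set of measure $\ls1$. In case (T) its integral is bounded below, since $\int\rho=1$. In both cases $S(1-b)\ge c>0$, so the first term is at least $P_1+cP_2$.

We have $\norm{\nabla\varphi}_2^2\le P_1\ls1$ and $\norm{\nabla\varphi}_d\ls1$ for each $d\in[2,\infty)$. Hence $|a(u,\varphi)|\ls D^{1/2}P_1^{1/2}$. Splitting at $\rho=2$ and using $\gamma>\frac32$, we find
\begin{align*}
|(u,u\cdot\nabla\varphi)_\rho|\ls|u|_\rho^{\frac12}\norm u_6^{\frac32}\norm{\nabla\varphi}_2+\norm u_6^2\ls D^{\frac34}P_1^{\frac14}+D .
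\end{align*}
By \eqref{eq:renorm}, $\partial_t\varphi=\nabla S\zeta$ with $\zeta:=\Div(bu)+(\rho b'-b)\Div u$. Since $b$ is bounded in $L^3\cap L^\infty$, there holds $\norm{S\zeta}_2+\norm{\nabla S\zeta}_{L^2\cap L^6}\ls D^{1/2}$. Therefore
\begin{align*}
|(u,\partial_t\varphi)_\rho|=\Big|-\int\Div u\;S\zeta+\int nu\cdot\nabla S\zeta\Big|\overset{\eqref{eq:elem}}\ls D .
\end{align*}
Young's inequality gives $\ddt J\ge c(P_1+P_2)-CD$. For small $\delta>0$, the functional $\mathcal L:=\E-\delta J$ thus satisfies
\begin{align}\label{eq:L}
\mathcal L\sim\E,\qquad\ddt\mathcal L\le-c\widetilde D,\qquad\text{where }\widetilde D:=D+P_1+P_2 .
\end{align}

\textbf{Step 2: Case (T).} We have $|u|_\rho^2\ls D$ and $\norm{b-\int b}_2^2\ls P_1$. Let $\rho_*:=\bar p^{1/\gamma}\ge1$. Then $|\rho-\rho_*|\le|p-\bar p|$, and so
\begin{align*}
0\le\bar p-1\ls\rho_*-1\le\int|p-\bar p|\ls P_1^{\frac12}+P_2 .
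\end{align*}
Since $\int b=\bar p-1-P_2$ and $P_2\ls1$, we obtain $\E\ls\widetilde D$. By \eqref{eq:L} the decay is exponential.

\textbf{Step 3: Case (P).} Let $U:=(\sqrt\gamma\,n,\rho u)$ and $R\le1$. From $u=\rho u-nu$, \eqref{eq:elem}, and Bernstein's inequality, we deduce
\begin{align*}
\E\ls\norm u_{H^1}^2+\norm b_2^2+P_2\ls R^{-2}\widetilde D+\norm{\Pi_RU}_2^2+R^3\E^2 .
\end{align*}
For $R\le R_0(\E_0)$ the last term can be absorbed. This leaves the Nash-type inequality
\begin{align}\label{eq:nash}
\E\ls R^{-2}\widetilde D+\norm{\Pi_RU}_2^2 .
\end{align}
To control the low frequencies, we write \eqref{eq:ns} as
\begin{align*}
\partial_tn+\Div(\rho u)=0,\qquad\partial_t(\rho u)+\gamma\nabla n-L(\rho u)=-\Div(\rho u\otimes u)-(\gamma-1)\nabla H-L(nu).
\end{align*}
We test with plane wave solutions of the adjoint of the left-hand side, which amounts to Duhamel's formula for $\hat U(\xi)$. The linear flow does not increase $|\hat U(\xi)|$. For $|\xi|\le1$, the Fourier transform of the right-hand side is $\ls|\xi|(\E+D)$ by \eqref{eq:elem}. Since $\int_0^\infty D\le\E_0$, it follows that
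\begin{align}\label{eq:dual}
\norm{\Pi_RU(t)}_2^2\ls\norm{\Pi_RU_0}_2^2+R^5(1+t)^2 .
\end{align}
We choose $R^2=C_1/(t+t_1)$, first with $C_1$ and then with $t_1$ large. Combining \eqref{eq:L}, \eqref{eq:nash}, and \eqref{eq:dual} yields
\begin{align*}
\ddt\big((t+t_1)^2\mathcal L\big)\ls(t+t_1)\Big(\norm{\Pi_RU_0}_2^2+(t+t_1)^{-\frac12}\Big).
\end{align*}
Because $U_0\in L^1+L^2$, the norm $\norm{\Pi_RU_0}_2$ tends to zero with $R$. It is also $\ls\V_0R^{3/2}$. An integration in time finishes the proof.
\end{proof}

\section{Entering the subcritical regime}\label{S:excess}

This section contains the proof of Proposition~\ref{prop:2}. We assume $\E\le1$ throughout.

\subsection{The excess}\label{ss:def}

Fix a level $k\ge2$ and a frequency $\Lambda\ge1$. Write $K:=k^{1/\gamma}\le k^{2/3}$ and $\Pi:=\Pi_\Lambda$. We define the truncated pressure, the velocity that it induces, and the potential energy above level $k$ by
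\begin{align*}
q:=\min\{p,k\}-\rb,\qquad z:=\nu^{-1}\nabla\Delta^{-1}q,\qquad H^k(\rho):=\one_{\rho>K}\,\frac{\rho^\gamma-k-\gamma k(\rho/K-1)}{\gamma-1}.
\end{align*}
Then $a(z,f)=\int q\Div f$. The function $H^k$ is nonincreasing in $k$, and by homogeneity
\begin{align}\label{eq:Hk}
0\le H^k\ls\min\{H,(p-k)_+\},\qquad p\ls H^k\ \text{ if }\rho>2K,\qquad(p-k)_+^2\ls kH^k\ \text{ if }\rho\le2K .
\end{align}
The function $b=H-H^k$ is affine for large $\rho$ and satisfies $\rho b'-b=q$. Moreover $\rho q'-q=\gamma\rb+g$, where $g=(\gamma-1)q$ for $p<k$ and $g=-q-\gamma\rb$ for $p\ge k$. In particular $|g|\ls|q|$. Lemma~\ref{l:test} gives
\begin{align}
\ddt\int(H-H^k)&=-\int q\Div u,\label{eq:dtH}\\
\nu\,\partial_tz&=-\gamma\rb\,Qu-Q(qu)-\nabla\Delta^{-1}(g\Div u).\label{eq:dtz}
\end{align}
Since $q\in L^\infty_t(L^2_x\cap L^\infty_x)$, we have $\partial_tz\in L^2_t(L^2_x\cap L^6_x)$ locally in time. Hence $(1-\Pi)z$ is admissible.

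At each time, let $v$ be the minimizer of $k|u-v|_\rho^2+a(v-z,v-z)$ in the affine space $(1-\Pi)z+\Pi\X$. With
\begin{align*}
y:=u-v,\qquad w:=v-z,
\end{align*}
the gradient $\nabla w$ has frequencies at most $\Lambda$, and $v$ is characterized by
\begin{align}\label{eq:EL}
a(w,\varphi)=k\,(y,\Pi\varphi)_\rho\qquad\text{for all }\varphi\in\X .
\end{align}
We also need the dual field $\psi\in\Pi\X$ that minimizes $k|y-\psi|_\rho^2+a(\psi,\psi)$. It satisfies
\begin{align}\label{eq:psi}
a(\psi,\varphi)=k\,(y-\psi,\Pi\varphi)_\rho\quad\text{for all }\varphi\in\X,\qquad\text{and hence}\quad|\psi|_\rho^2+\tfrac1ka(\psi,\psi)\le|y|_\rho^2 .
\end{align}
Both problems are coercive by Lemma~\ref{l:norms}. On the torus, testing \eqref{eq:EL} with constants shows $\int\rho y=\int\rho v=0$. Thus the Sobolev inequality \eqref{eq:sob} applies to $u$, $v$, and $y$ in all three settings.

The field $v$ is admissible. Indeed, $V:=v-(1-\Pi)z\in\Pi\X$ solves
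\begin{align*}
k(V,\varphi)_\rho+a(V,\varphi)=k\big(u-(1-\Pi)z,\varphi\big)_\rho+a(\Pi z,\varphi)\qquad\text{for all }\varphi\in\Pi\X .
\end{align*}
By Lemma~\ref{l:test}, \eqref{eq:dtz}, and Bernstein's inequality, the bilinear form on the left and the functional on the right are locally $H^1$ in time, in the norms induced by $\Pi\X$. The form is uniformly coercive, so $V$ is locally in $H^1_t(\Pi\X)$. In particular $\partial_tw=\partial_tV-\Pi\partial_tz\in\Pi\X$.

We define the excess, its dissipation, and an auxiliary first-order functional by
\begin{align*}
e:=\tfrac12|y|_\rho^2+\int H^k,\qquad\Dk:=a(y,y)+k\int H^k,\qquad M:=e+\frac1{2k}a(w,w).
\end{align*}
Finally, we collect the nonlinear terms in
\begin{align*}
r:=\partial_tz+u\cdot\nabla v,\qquad\text{so that}\qquad\dot v=\partial_tw+r .
\end{align*}

\subsection{Algebraic relationships}

We fix
\begin{align*}
\alpha:=\tfrac{19}{10},\qquad\Theta:=2^{30},\qquad k_j:=\Theta^j,\qquad\Lambda_j:=k_j^{6/7}\qquad(j\ge1),
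\end{align*}
and give the index $j$ to the objects associated with $(k_j,\Lambda_j)$. We drop the index where no confusion can arise. All statements of this subsection concern a fixed time.

Comparing $v_1$ with the competitor $(1-\Pi_1)z_1$ and using $\norm{q_1}_2^2\ls\E$, we see that
\begin{align}\label{eq:base}
e_1+\norm{\nabla w_1}_2^2+\norm{q_1}_2^2\ls\E .
\end{align}
If $\int H^k\ls k^{-\alpha}$ at some level, then \eqref{eq:Hk} yields
\begin{align}\label{eq:tail}
\norm{\rho\one_{\rho>2K}}_s\ls k^{-\alpha/s}\qquad\text{for }1\le s\le\gamma,
\end{align}
and consequently
\begin{align}\label{eq:high}
|(1-\Pi)f|_\rho^2\ls\big(K\Lambda^{-2}+k^{-\frac{19}{15}}\big)\norm{\nabla f}_2^2\ls k^{-\frac{22}{21}}\norm{\nabla f}_2^2 .
\end{align}

\begin{lemma}[Comparison of two levels]\label{l:levels}
If $e_j\le k_j^{-\alpha}$, then
\begin{align}
k_je_{j+1}+\norm{q_{j+1}-q_j}_2^2+\norm{\nabla(w_{j+1}-w_j)}_2^2&\ls k_je_j,\label{eq:crude}\\
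e_{j+1}&\le\tfrac14k_{j+1}^{-\alpha}+Ck_{j+1}^{-1}\Dk_{j+1}.\label{eq:coercive}
\end{align}
\end{lemma}

\begin{proof}
We omit the index $j$ and mark level $j+1$ by a tilde. Since $H^{\tilde k}\le H^k$, estimate \eqref{eq:high} holds for both $\Pi$ and $\tilde\Pi$. We have $0\le\tilde q-q\le\min\{(p-k)_+,\tilde k\}$, so \eqref{eq:Hk} gives $(\tilde q-q)^2\ls kH^k$. Thus $\zeta:=\tilde z-z$ satisfies
\begin{align*}
\norm{\nabla\zeta}_2^2\ls\norm{\tilde q-q}_2^2\ls ke,\qquad|(1-\tilde\Pi)\zeta|_\rho^2\ls e .
\end{align*}
The field $\varphi:=\tilde v-v-(1-\tilde\Pi)\zeta$ lies in $\tilde\Pi\X$, and
\begin{align*}
\tilde w-w=\varphi-\tilde\Pi\zeta,\qquad\tilde y=y-\varphi-(1-\tilde\Pi)\zeta .
\end{align*}
We test \eqref{eq:EL} with $\varphi$ at both levels and subtract:
\begin{align*}
a(\varphi,\varphi)+\tilde k|\varphi|_\rho^2=a(\zeta,\varphi)+\tilde k\big(y-(1-\tilde\Pi)\zeta,\varphi\big)_\rho-k\big(y,\varphi-(1-\Pi)\varphi\big)_\rho .
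\end{align*}
By \eqref{eq:high}, the right-hand side is $\ls(ke)^{1/2}(\norm{\nabla\varphi}_2+k^{1/2}|\varphi|_\rho)$. Hence $\norm{\nabla\varphi}_2^2+k|\varphi|_\rho^2\ls ke$, which implies \eqref{eq:crude}.

Next we test \eqref{eq:EL} with $\tilde y$ at both levels. Using \eqref{eq:high} and \eqref{eq:crude}, we obtain
\begin{align*}
\tilde k|\tilde y|_\rho^2&=k(y,\tilde y)_\rho+a(\tilde w-w,\tilde y)+\tilde k\big(\tilde y,(1-\tilde\Pi)\tilde y\big)_\rho-k\big(y,(1-\Pi)\tilde y\big)_\rho\\
&\le k|y|_\rho|\tilde y|_\rho+C(ke)^{\frac12}\norm{\nabla\tilde y}_2 .
\end{align*}
The constant $C$ depends on $\Theta$, but the first term carries no constant. Dividing by $\tilde k=\Theta k$ and applying Young's inequality to both terms yields
\begin{align*}
\tfrac12|\tilde y|_\rho^2\le2\Theta^{-2}e+C\tilde k^{-1}a(\tilde y,\tilde y).
\end{align*}
Since $2\Theta^{\alpha-2}=\frac14$, this proves \eqref{eq:coercive}.
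\end{proof}

\begin{lemma}[Error estimates]\label{l:error}
Let $j\ge2$ and suppose that $e_i\le k_i^{-\alpha}$ for all $i<j$. Then at level $j$ there holds $e\ls k^{-\alpha}$, and
\begin{align}
\norm q_{L^2\cap L^{14/5}}+\norm{\nabla w}_{L^2\cap L^{d_*}}+\norm{\nabla\psi}_{L^2\cap L^{d_*}}&\ls1,\label{eq:low}\\
\norm{\nabla w}_\infty+\norm{\nabla\psi}_\infty&\ls k^{\frac{117}{140}},\label{eq:sup}\\
|r|_\rho^2+|u\cdot\nabla\psi|_\rho^2&\ls1+k^{\frac45}a(y,y).\label{eq:r}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1: Telescoping.} The bound on $e$ is contained in \eqref{eq:crude}. For $i<j$, the same estimate and $|q_{i+1}-q_i|\ls k_i$ give $\int|q_{i+1}-q_i|^{14/5}\ls k_i^{-1/10}$. With Bernstein's inequality it also gives
\begin{align*}
\norm{\nabla(w_{i+1}-w_i)}_d\ls k_i^{\frac67(\frac32-\frac3d)-\frac9{20}}\qquad\text{for }2\le d\le\infty .
\end{align*}
The exponent is negative for $d<\frac{40}{13}$, and in particular for $d\le d_*$. It equals $\frac{117}{140}$ for $d=\infty$. By \eqref{eq:psi}, $\nabla\psi_j$ obeys the same bound with $k_j$ in place of $k_i$. Summing over $i$ and using \eqref{eq:base}, we obtain \eqref{eq:low} and \eqref{eq:sup}.

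Interpolation, the Calder\'on--Zygmund inequality, and \eqref{eq:sob} now yield
\begin{align}\label{eq:Ld}
\norm{\nabla v}_2+\norm v_7+\norm v_{42}\ls1,\qquad\norm q_d+\norm{\nabla v}_d+\norm{\nabla\psi}_d\ls k^{1-\frac{14}{5d}}
\end{align}
for each fixed $d\in[\frac{14}5,\infty)$.

\textbf{Step 2: Proof of \eqref{eq:r}.} The linear term in \eqref{eq:dtz} satisfies
\begin{align*}
\rb\,|Qu|_\rho^2\ls\rb\,\norm u_{H^1}^2\ls1+D\ls1+a(y,y).
\end{align*}
Each of the remaining terms in $r$ and $u\cdot\nabla\psi$ has the form $Nu$, where $Nf$ is one of
\begin{align*}
f\cdot\nabla v,\qquad f\cdot\nabla\psi,\qquad Q(qf),\qquad\nabla\Delta^{-1}(g\Div f).
\end{align*}
We split $Nu=Nv+Ny$. From \eqref{eq:Ld} we deduce
\begin{align*}
\norm{Nv}_2\ls1,\qquad\norm{Nv}_{21/8}\ls1,\qquad\norm{Nv}_6\ls k^{\frac35}.
\end{align*}
For the first three forms of $N$, these follow from H\"older's inequality with the pairs of exponents $(7,\frac{14}5)$, $(42,\frac{14}5)$, and $(42,7)$. For the last form, they follow from Sobolev's inequality and the pairs $(\frac{12}5,\frac{12}5)$, $(\frac{14}5,\frac{14}5)$, and $(4,4)$.

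On $\{2<\rho\le2K\}$ we have $\rho^{21/5}\le p^{14/5}\ls|q|^{14/5}$. We use the three bounds on $\{\rho\le2\}$, $\{2<\rho\le2K\}$, and $\{\rho>2K\}$, respectively. In view of \eqref{eq:tail},
\begin{align*}
|Nv|_\rho^2\ls\norm{Nv}_2^2+\norm{Nv}_{21/8}^2+k^{-\frac{19}{15}}\norm{Nv}_6^2\ls1 .
\end{align*}

For $2\le s<6$ and $\frac1d=\frac1s-\frac16$, the same inequalities give $\norm{Ny}_s\ls k^{1-\frac{14}{5d}}\norm{\nabla y}_2$. We use $s=2$ on $\{\rho\le2K\}$. On $\{\rho>2K\}$ we use \eqref{eq:tail} in $L^\gamma$ and $s=\frac{2\gamma}{\gamma-1}$, which is less than $6$ because $\gamma>\frac32$. The result is
\begin{align*}
|Ny|_\rho^2\ls\Big(k^{\frac23+\frac2{15}}+k^{\frac2{15}+\frac9{10\gamma}}\Big)\norm{\nabla y}_2^2\ls k^{\frac45}a(y,y).
\end{align*}
\end{proof}

\subsection{Differential relationships}

The next lemma holds for any $k\ge2$ and $\Lambda\ge1$. We denote by $\mathfrak d:=-\ddt\E-D$ the defect in the energy balance, which is nonnegative by \textbf{(H)}.

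\begin{lemma}[Evolution of the excess]\label{l:evol}
There holds
\begin{align}
\ddt M+a(y,y)+\int(p-k)_+\Div v+\mathfrak d&=-k(y,\Pi y)_\rho-(r,y)_\rho,\label{eq:dtM}\\
\ddt e+a(y,y)+\int(p-k)_+\Div(v+\psi)+\mathfrak d&=k\big(\psi,(1-\Pi)y\big)_\rho-(y,u\cdot\nabla\psi)_\rho-(r,y-\psi)_\rho .\label{eq:dte}
\end{align}
\end{lemma}

\begin{proof}
We write $e=\E-\int(H-H^k)-(u,v)_\rho+\frac12|v|_\rho^2$ and differentiate, using \eqref{eq:dtH} and Lemma~\ref{l:test}. Since $p-\rb=q+(p-k)_+$ and $u-z=y+w$, this gives
\begin{align}\label{eq:rel}
\ddt e+a(y+w,y)+\int(p-k)_+\Div v+\mathfrak d=-(r,y)_\rho-(y,\partial_tw)_\rho .
\end{align}
By \eqref{eq:EL} we have $(y,\partial_tw)_\rho=\frac1{2k}\ddt a(w,w)$ and $a(w,y)=k(y,\Pi y)_\rho$. This proves \eqref{eq:dtM}.

For \eqref{eq:dte} we eliminate $\partial_tw$ by duality. Differentiating \eqref{eq:EL} for a fixed $\varphi\in\Pi\X$, again by Lemma~\ref{l:test}, we find
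\begin{align*}
\tfrac1ka(\partial_tw,\varphi)+(\partial_tw,\varphi)_\rho=(y,u\cdot\nabla\varphi)_\rho+\int(p-k)_+\Div\varphi-a(y+w,\varphi)-(r,\varphi)_\rho .
\end{align*}
By separability, at almost every time this holds for all $\varphi\in\Pi\X$, so we may take $\varphi=\psi$. By \eqref{eq:psi} the left-hand side then equals $(y,\partial_tw)_\rho$. We insert the result into \eqref{eq:rel}. The viscous terms combine to
\begin{align*}
a(y+w,y-\psi)&=a(y,y)+a(w,y-\psi)-a(\psi,y)\\
&=a(y,y)+k(y,\Pi y-\psi)_\rho-k(y-\psi,\Pi y)_\rho=a(y,y)-k\big(\psi,(1-\Pi)y\big)_\rho,
\end{align*}
where we used \eqref{eq:EL} and \eqref{eq:psi}. This proves \eqref{eq:dte}.
\end{proof}

\begin{lemma}\label{l:ode}
There is $j_0=j_0(\gamma,\mu,\nu)$ with the following property. If $j>j_0$ and $e_i\le k_i^{-\alpha}$ for all $i<j$ on an open time interval, then on this interval
\begin{align}\label{eq:odej}
\ddt e_j+c\,\Dk_j\le Ck_j^{\frac{20}{21}-\alpha}.
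\end{align}
\end{lemma}

\begin{proof}
On $\{p>k\}$ we have $\nu\Div z\ge k-C$, where $C$ accounts for $\rb$ and, on the torus, for the mean of $q$. For large $k$, estimate \eqref{eq:sup} therefore implies $\nu\Div(v+\psi)\ge k/2$ on this set. By \eqref{eq:Hk},
\begin{align*}
\int(p-k)_+\Div(v+\psi)\ge ck\int H^k .
\end{align*}
By \eqref{eq:psi}, \eqref{eq:high}, and \eqref{eq:r}, the right-hand side of \eqref{eq:dte} is at most
\begin{align*}
Ce^{\frac12}\Big(1+\big(k^{\frac{10}{21}}+k^{\frac25}\big)\norm{\nabla y}_2\Big)\le\tfrac12a(y,y)+C\big(e^{\frac12}+k^{\frac{20}{21}}e\big).
\end{align*}
We conclude using $\mathfrak d\ge0$, $e\ls k^{-\alpha}$, and $\frac\alpha2<\frac{20}{21}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:2}}

\begin{proof}
\textbf{Step 1: Induction over the levels.} We construct times $0=t_1\le t_2\le\dots\le1$ such that
\begin{align}\label{eq:ind}
e_j(t)\le k_j^{-\alpha}\qquad\text{for }t>t_j .
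\end{align}
None of the constants above depends on $j_0$, so we are free to increase $j_0$ below. Once $j_0$ is fixed, \eqref{eq:base} and \eqref{eq:crude} show that \eqref{eq:ind} holds with $t_j=0$ for all $j\le j_0$, provided that $\eps$ is small enough.

Let $j>j_0$, and suppose that \eqref{eq:ind} holds at all lower levels. On $(t_{j-1},\infty)$ we combine \eqref{eq:odej} with \eqref{eq:coercive}:
\begin{align*}
\ddt e_j+ck_j\big(e_j-\tfrac14k_j^{-\alpha}\big)\le Ck_j^{\frac{20}{21}-\alpha}.
\end{align*}
For large $j_0$, the right-hand side is at most $\frac c4k_j^{1-\alpha}$. Since $e_j\ls k_j^{-\alpha}$ on the same interval, integration yields
\begin{align*}
e_j(t)\le\Big(\tfrac12+C\exp\big(-ck_j(t-t_{j-1})\big)\Big)k_j^{-\alpha}.
\end{align*}
Thus \eqref{eq:ind} holds with $t_j:=t_{j-1}+C/k_j$. For large $j_0$, the sum of these increments is at most $1$.

\textbf{Step 2: Passage to the limit.} For $t>1$, estimate \eqref{eq:low} holds at every level. Integrating \eqref{eq:odej} shows that $\nabla y_j\to0$ in $L^2_tL^2_x$ on bounded subintervals of $(1,\infty)$. Moreover $q_j\to p-\rb$ in $L^2$, by monotonicity and \eqref{eq:low}. Along a subsequence we therefore have, for almost every $t>1$,
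\begin{align*}
\nabla w_j=\nabla u-\nabla y_j-\nabla z_j\longrightarrow\nabla u-\nu^{-1}\nabla^2\Delta^{-1}(p-\rb)\qquad\text{in }L^2 .
\end{align*}
Now \eqref{eq:sub} follows from \eqref{eq:low}, Fatou's lemma, and the Calder\'on--Zygmund inequality.
\end{proof}

\section{Regularity in the subcritical regime}\label{S:late}

In this section we work under the assumptions of Proposition~\ref{prop:3}. We first bound the density. Then we return to Lemma~\ref{l:evol} with a different choice of $\Lambda$.

\subsection{The bound on the density}

\begin{lemma}\label{l:rho}
For $t>2$ there holds $\norm\rho_\infty+\norm u_\infty+\norm{\nabla u}_3\ls1$.
\end{lemma}

\begin{proof}
\textbf{Step 1: A damped variable.} For $t>1$, estimates \eqref{eq:sub} and \eqref{eq:sob} show that $u$ is bounded in $L^6\cap L^{42}$ and $\rs$ in $L^1\cap L^{21/5}$. Together with $\E\le1$, this bounds $\rho u$ in $L^2\cap L^{42/11}$ and $\rho|u|^2$ in $L^1\cap L^2$. Since $\frac{42}{11}>3$, the function $G:=\Delta^{-1}\Div(\rho u)$ satisfies $\norm G_\infty\ls1$. The momentum equation gives $\partial_tG=F-\Delta^{-1}\Div\Div(\rho u\otimes u)\in L^\infty_tL^2_x$. In other words,
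\begin{align*}
\dot G=F+\Co,\qquad\Co:=\sum_{i,j}u_i\,\partial_i\partial_j\Delta^{-1}(\rho u_j)-\partial_i\partial_j\Delta^{-1}(\rho u_iu_j).
\end{align*}
Let $\sigma:=\rho\exp(G/\nu)\sim\rho$. Fix $\sigma_0\ls1$ so large that $\sigma>\sigma_0$ implies $\rho>2$ and $p>2\bar p$. Let $\Phi\in C^1$ be nondecreasing, zero on $[0,1]$, and constant near infinity, and let $B(t)\ge\sigma_0$ be a $C^1$ function. Then
\begin{align}\label{eq:sigma}
\nu\ddt\int\rho\,\Phi\Big(\frac\sigma B\Big)=\int\rho\,\frac\sigma B\,\Phi'\Big(\frac\sigma B\Big)\Big(\bar p-p+\Co-\nu\frac{B'}B\Big).
\end{align}
To justify this, we mollify the continuity equation in space. The commutator tends to zero in $L^1_{\mathrm{loc}}$ by \cite[Lemma~II.1]{DL}, because $\rho$ and $\nabla u$ are locally square integrable. The function $G$ is locally $H^1$ in space-time. The function $\Psi(\rho,G,t):=\rho\Phi(\sigma/B)$ has bounded first derivatives on the relevant range, locally in time. Hence the chain rule gives, in the limit,
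\begin{align*}
\partial_t[\Psi]+\Div(\Psi u)=(\Psi-\rho\Psi_\rho)\Div u+\Psi_G\dot G+\Psi_t .
\end{align*}
Since $\Psi$ and $\Psi u$ are integrable, an integration in space yields \eqref{eq:sigma}.

\textbf{Step 2: Higher integrability.} Let $m\in\{42,\infty\}$ and $\ell\ge\frac{21}5$. Suppose that $\norm u_m\ls1$ and $\int_t^{t+1}\int\rs^\ell\ls1$ for all $t>t_*\geq1$. Define
\begin{align*}
n:=\ell\Big(1-\frac2m\Big)-1,\qquad\frac1s:=\frac1\ell+\frac2m=1-\frac n\ell .
\end{align*}
The Calder\'on--Zygmund inequality gives $\norm\Co_s\ls1+\norm\rs_\ell$. Since $n+1\le\ell$, it follows that $\int\rs^n|\Co|\ls1+\int\rs^\ell$. In \eqref{eq:sigma} we take $B=\sigma_0$, use $\bar p-p\le-p/2$, and multiply by a cut-off in time. We then let $\Phi'(\lambda)$ increase to $\lambda^{n-2}\one_{\lambda>1}$. For any $\delta>0$ we obtain, with a constant depending on $\delta$ and $\ell$,
\begin{align*}
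\int\rs^n(t)+\int_t^{t+1}\!\!\int\rs^{n+\gamma}\ls1\qquad\text{for }t>t_*+\delta .
\end{align*}
Thus $\ell$ may be replaced by $n+\gamma$.

We first iterate with $m=42$, starting from $\ell=\frac{21}5$. The map $\ell\mapsto\frac{20}{21}\ell+\gamma-1$ has the attracting fixed point $21(\gamma-1)$. Hence $n$ increases to $20\gamma-21$, which exceeds $6\gamma$. After finitely many steps, $p-\rb$ is bounded in $L^2\cap L^6$. By \eqref{eq:sub}, $\nabla u$ is then bounded in $L^2\cap L^{d_*}$, and so $u$ is bounded in the H\"older space $C^{1/61}$.

We continue with $m=\infty$, gaining $\gamma-1$ in each step, until $n\ge200$. The total number of steps depends only on $\gamma$. Choosing $\delta$ accordingly, we have all these bounds for $t>\frac32$.

\textbf{Step 3: A barrier.} The kernel of $\partial_i\partial_j\Delta^{-1}$ is $O(|x|^{-3})$, and its local part cancels in $\Co$. For $t>\frac32$, therefore,
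\begin{align*}
|\Co(x)|\ls\int\frac{\min\{1,|x-x'|^{1/61}\}}{|x-x'|^3}\,|\rho u|(x')\dd x'\ls\norm{\rho u}_{200}+\norm{\rho u}_2\ls1 .
\end{align*}
Let $t_*\ge\frac32$, and take $B(t):=B_0(t-t_*)^{-1/\gamma}$ on $(t_*,t_*+1)$. On $\{\sigma>B\}$, the last factor in \eqref{eq:sigma} is at most
\begin{align*}
C-cB^\gamma+\frac{\nu}{\gamma B_0^\gamma}B^\gamma,
\end{align*}
which is negative for a sufficiently large constant $B_0$. Hence $\int\rho\Phi(\sigma/B)$ is nonincreasing. It tends to zero as $t\downarrow t_*$, because $B\to\infty$ and $\int\rs^\gamma\ls1$. Choosing $\Phi$ positive on $(1,\infty)$, we conclude that $\sigma\le B$. As $t_*\geq\frac32$ was arbitrary, this shows $\rho\ls1$ for $t>2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:3}}

\begin{proof}
Let $t>2$. We use the construction of Subsection~\ref{ss:def} with $\Lambda=k$, where $k$ is so large that $p<k$. Then $H^k=0$, and $q=p-\rb$ and $z$ do not depend on $k$. By Lemma~\ref{l:rho},
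\begin{align}\label{eq:high2}
|(1-\Pi)f|_\rho\ls k^{-1}\norm{\nabla f}_2 .
\end{align}
We set $Y:=k^2e=\frac12k^2|y|_\rho^2$.

\textbf{Step 1: First-order estimate and energy equality.} Comparing $v$ with the competitor $(1-\Pi)z+\Pi u$ gives $kM\ls\norm{\nabla(u-z)}_2^2\ls1$. Hence $\nabla w$, $\nabla v$, and $\nabla y$ are bounded in $L^2$. By \eqref{eq:dtz} and Lemma~\ref{l:rho}, so is $r$. We multiply \eqref{eq:dtM} by $k$ and use \eqref{eq:high2}:
\begin{align*}
\ddt(kM)+k\,a(y,y)+2Y\le CY^{\frac12}.
\end{align*}
It follows that
\begin{align}\label{eq:first}
\int_t^{t+1}\big(Y+k\,a(y,y)\big)\dd s\ls1 .
\end{align}
As $k\to\infty$, every term of \eqref{eq:dtM} other than $\mathfrak d$ therefore tends to zero in distributions. Thus $\mathfrak d=0$, which is the energy equality.

\textbf{Step 2: Second-order estimate.} Equation \eqref{eq:EL} says that
\begin{align}\label{eq:ell}
-Lw=\Pi(k\rho y),\qquad\text{so that}\qquad\norm{\nabla^2w}_2\ls Y^{\frac12}.
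\end{align}
We claim that $r=\dot z+u\cdot\nabla w$ satisfies $\norm{\nabla r}_2\ls1+Y^{1/2}$. For the second summand, use
\begin{align*}
\norm{\nabla(u\cdot\nabla w)}_2\le\norm{\nabla u}_3\norm{\nabla w}_6+\norm u_\infty\norm{\nabla^2w}_2 .
\end{align*}
For the first summand, \eqref{eq:renorm} gives $\dot p=-\gamma p\Div u$ in distributions. Hence
\begin{align*}
\Div\dot z=-\frac\gamma\nu\,p\Div u+\sum_{i,j}\partial_iu_j\,\partial_jz_i,\qquad\curl\dot z=\sum_j\nabla u_j\times\partial_jz,
\end{align*}
where on the torus the mean is subtracted in the first identity. Both expressions are bounded in $L^2$, since $\norm{\nabla u}_3+\norm{\nabla z}_6\ls1$. This proves the claim.

Comparing $\psi$ with the competitor $\Pi y$ and using \eqref{eq:high2}, we see that $\norm{\nabla\psi}_2\ls\norm{\nabla y}_2$. Since $r\in\X$, we may use \eqref{eq:psi} to write
\begin{align*}
(r,y-\psi)_\rho=\tfrac1ka(\psi,r)+\big((1-\Pi)r,y-\psi\big)_\rho .
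\end{align*}
We now multiply \eqref{eq:dte} by $k^2$ and obtain
\begin{align*}
\ddt Y+k^2a(y,y)\le CY^{\frac12}k\norm{\nabla y}_2+C\norm{\nabla r}_2\big(k\norm{\nabla y}_2+Y^{\frac12}\big)\le\tfrac12k^2a(y,y)+C(1+Y).
\end{align*}
In combination with \eqref{eq:first}, this yields, uniformly in $k$,
\begin{align*}
Y(t)+\int_t^{t+1}k^2a(y,y)\dd s\ls1\qquad\text{for }t>3 .
\end{align*}

\textbf{Step 3: Conclusion.} By Step~2 and \eqref{eq:sob}, the field $k\rho y$ is bounded in $L^\infty_tL^2_x\cap L^2_tL^6_x$ on unit subintervals of $(3,\infty)$. By \eqref{eq:first}, $\nabla w\to\nabla(u-z)$ there as $k\to\infty$. Passing to a weak limit in \eqref{eq:ell}, we find that
\begin{align*}
L(u-z)=\nabla F-\mu\curl\omega
\end{align*}
is bounded in the same space. By the Helmholtz decomposition, so are $\nabla F$ and $\nabla\omega$. Then $F$ and $\omega$, and hence $\nabla u$, are bounded in $L^\infty_tL^6_x$. This establishes \eqref{eq:class}.

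Finally, the bound on the density implies $\norm F_2^2\ls D+\E$, so that $\int_t^{t+1}\norm F_2^2\ls\E(t)$. Estimate \eqref{eq:Fint} follows from the Gagliardo--Nirenberg inequality $\norm F_\infty\ls\norm F_2^{1/4}\norm{\nabla F}_6^{3/4}$ and H\"older's inequality in time.
\end{proof}

\appendix

\section{Elementary bounds}

The definition of $H$ gives $\int\rs^\gamma\ls\E$. If $\rb=1$, it also gives $|\{\rho<\frac12\}|\ls\E$.

\begin{lemma}\label{l:norms}
The quantity $|f|_\rho^2+a(f,f)$ is equivalent to $\norm f_\X^2$, uniformly in time. Moreover, for $f\in\X$ and $2\le d<3$,
\begin{align}\label{eq:sob}
\norm f_{\frac{3d}{3-d}}\ls\norm{\nabla f}_d,\qquad\text{provided that $\textstyle\int\rho f=0$ in case (T).}
\end{align}
\end{lemma}

In case (V) the constant in the equivalence depends on the mass. There we use the equivalence only qualitatively, in Subsection~\ref{ss:def}.

\begin{proof}
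We have $a(f,f)\sim\norm{\nabla f}_2^2$. The upper bound on $|f|_\rho$ follows from $\rho\le2+\rs$ with $\rs\in L^{3/2}$, and in case (V) from $\rho\in L^{3/2}$. The lower bound is trivial in case (V), and in case (P) it follows from $|\{\rho<\frac12\}|\ls\E$. On $\R^3$, \eqref{eq:sob} is the usual Sobolev inequality. On the torus, the lower bound and \eqref{eq:sob} follow from the Sobolev--Poincar\'e inequality and $|\int f-\int\rho f|\le\norm\rho_{6/5}\norm{f-\int f}_6$.
\end{proof}

We call a vector field $\varphi$ \emph{admissible} if, locally in time,
\begin{align*}
\varphi\in H^1_tL^6_x,\qquad\rb\,\varphi\in H^1_tL^2_x,\qquad\nabla\varphi\in L^\infty_tL^d_x\ \text{ for all }d\in[2,\infty),\qquad\Div\varphi\in L^\infty_tL^\infty_x .
\end{align*}
Time-independent elements of $\Pi_\Lambda\X$ are admissible by Bernstein's inequality.

\begin{lemma}\label{l:test}
Equation \eqref{eq:renorm} holds for every continuous, piecewise $C^1$ function $b$ that is affine near infinity, with $b'$ the right derivative. For $b=H-H^k$ it may be integrated over $\Omega$. For admissible $\varphi$ and $\chi$ there holds
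\begin{align*}
\ddt(u,\varphi)_\rho=(u,\dot\varphi)_\rho+\int(p-\rb)\Div\varphi-a(u,\varphi),\qquad\ddt(\varphi,\chi)_\rho=(\dot\varphi,\chi)_\rho+(\varphi,\dot\chi)_\rho .
\end{align*}
\end{lemma}

\begin{proof}
For the first statement, subtract a multiple of the continuity equation and approximate $b$ by one-sided averages. For $b=H-H^k$ we have $b(\rho)\in L^\infty_t(L^1_x\cap L^\gamma_x)$, so the flux $b(\rho)u$ is integrable.

For the two identities, mollify $\varphi$ and $\chi$ and cut them off in space. Then test the momentum equation with $\varphi$ and the continuity equation with $\varphi\cdot\chi$. We may pass to the limit because, locally in time, the following hold.
\begin{itemize}
\item The momentum $\rho u$ lies in $L^2_t(L^2_x+L^{6/5}_x)$, and in $L^2_tL^{6/5}_x$ in case (V).
\item Since $\gamma>\frac32$, the tensor $\rho u\otimes u$ lies in $L^1_t(L^1_x\cap L^s_x)$ for some $s>1$.
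\item The function $p-\rb$ lies in $L^\infty_t(L^1_x+L^2_x)$, while the divergences of the approximations converge in $L^2$ and boundedly almost everywhere.
\end{itemize}
\end{proof}

\end{document}
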